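# Cross ratios of bounded rank and a quadratic bound for Lenstra's constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A,B$ be disjoint finite subsets of the projective line in characteristic zero. We prove that if their mixed cross ratios generate a group of rank $r$, then $\min(|A|,|B|)\ll (r+1)^2$. Consequently the Lenstra constant of a number field of degree $n$ is $O(n^2)$. The best previous asymptotic bound was Lenstra's $2^n$, from 1977. We deduce, without GRH, that Lenstra's two criteria for Euclidean fields apply to only finitely many fields. We also obtain a power bound in the two-set Erdős–Turán problem, Sárközy's conjecture on smooth numbers for all small exponents, and a new bound for periods of rational maps.

Implied constants are absolute unless stated otherwise.

## 1. Results

### The problem

The *Lenstra constant* $M(K)$ of a number field $K$ of degree $n$ is the largest size of a subset of $\mathcal O_K$ whose pairwise differences are all units. Lenstra [L] introduced it to construct Euclidean fields, and proved $M(K)\le 2^n$ by reduction modulo 2. Leutbecher and Niklasch [LN] gave infinitely many fields with $M(K)\ge 2n+O(1)$.

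In August 2026, Boutros, Cascudo, Cramer, van Gent and Xing [BCC], motivated by cryptography, recorded these as still the best known asymptotic bounds. In particular it was unknown whether $M(K)$ can grow exponentially. We show that its growth is polynomial.

### The main theorem

Represent points of $\mathbb P^1(k)$ by vectors in $k^2$, and write $x\wedge y=x_1y_2-x_2y_1$. For disjoint sets $A,B\subset\mathbb P^1(k)$, let $\Gamma(A,B)\subset k^*$ be the group generated by the cross ratios
$$\frac{(a\wedge b)(a'\wedge b')}{(a\wedge b')(a'\wedge b)}\qquad(a,a'\in A,\ b,b'\in B).$$

**Theorem 1.** *There is an effectively computable absolute constant $C$ with the following property. Let $k$ be a field of characteristic $0$, and let $A,B\subset\mathbb P^1(k)$ be finite and disjoint. If $\Gamma(A,B)$ has rank $r$, then*
$$\min(|A|,|B|)\le C(r+1)^2 .$$

The theorem of Beukers and Schlickewei [BS] on unit equations gives a bound exponential in $r$. The example $A=\{1,\dots,N\}$, $B=-A$ shows that the exponent 2 cannot be replaced by 1.

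**Corollary 2.** *Let $K$ be a number field of degree $n$, and let $S$ be a set of $s$ places containing the archimedean ones. A subset of $K$ whose pairwise differences are $S$-units has at most $2Cs^2+1$ elements. In particular,*
$$M(K)\le 2Cn^2+1.$$

So the growth exponent of the largest Lenstra constant in degree $n$ lies between 1 and 2. I do not determine its exact value.

### Further consequences

Lenstra proved that $K$ is norm-Euclidean if
$$M(K)>\frac{n!}{n^n}\Big(\frac4\pi\Big)^{r_2}|\Delta_K|^{1/2}\quad\text{or}\quad M(K)>\sigma_n\,\Gamma\Big(1+\frac n2\Big)\Big(\frac4{\pi n}\Big)^{n/2}|\Delta_K|^{1/2}.\tag{1}$$
Here $\Delta_K$ is the discriminant, $r_2$ is the number of complex places, and $\sigma_n$ is Rogers' packing constant. Lenstra noted that under GRH only finitely many fields satisfy (1). Pertile and Starichkova [PS] made this explicit, and replaced GRH by another unproved hypothesis.

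**Corollary 3.** *Unconditionally, only finitely many number fields satisfy either inequality in (1).*

Let $\omega(m)$ be the number of distinct prime factors of $m$.

**Corollary 4.** *Let $A,B$ be finite subsets of a field of characteristic $0$, each with at least $N\ge1$ elements.*

*(a) The set $A+B$ contains at least $cN^{1/2}-1$ multiplicatively independent elements, where $c>0$ is absolute. Hence its $j$-fold product set has $\gg_j N^{j/2}$ elements.*

*(b) If $A$ and $B$ consist of positive integers, then*
$$\omega\Big(\prod_{a\in A,\,b\in B}(a+b)\Big)\gg N^{1/2},\qquad \omega\Big(\prod_{a\in A,\,b\in B}(ab+1)\Big)\gg N^{1/2}.$$

For two sets of size $N$, the previous bounds in (b) were $\gg\log N$. They are due to Győry, Stewart and Tijdeman [GST], who extended a theorem of Erdős and Turán, and to Győry, Sárközy and Stewart [GSS]. I recall a 2026 announcement of the first bound in (b) in the special case $A=B$ (Erdős Problem 126), by a positivity argument. I cannot supply a reference. That recollection influenced the present approach, and I do not claim that case as new.

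Sárközy [S] conjectured that for $0<\varepsilon<1$ the set
$$\mathcal S_\varepsilon=\{m\ge1:\ m\text{ has no prime factor greater than }m^\varepsilon\}$$
is *asymptotically additively irreducible*. This means that it does not agree, up to finitely many elements, with a sumset $\mathcal A+\mathcal B$ of sets of positive integers with $|\mathcal A|,|\mathcal B|\ge2$. Elsholtz and Harper [EH] proved the weaker statement with three summands, for small $\varepsilon$.

**Corollary 5.** *There is an absolute $\varepsilon_0>0$ such that Sárközy's conjecture holds for $0<\varepsilon\le\varepsilon_0$.*

**Corollary 6.** *Let $K,S,s$ be as in Corollary 2, and let $\varphi\in K(z)$ be nonconstant with good reduction outside $S$. Every periodic point of $\varphi$ in $\mathbb P^1(K)$ has exact period $\ll s^2$.*

The period bound of Morton and Silverman [MS] is exponential in $[K:\mathbb Q]$. The bounds of order $s\log s$ of Benedetto [B] and Yap [Y] count all preperiodic points, but their constants depend on $\deg\varphi$. The constant in Corollary 6 is absolute.

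### Method

The starting point is the key idea of Bérczes, Evertse and Győry [BEG, §§5–6], in their count of binary forms with a given invariant order. They control the difference of two roots only up to one unknown factor attached to each root. These factors cancel in cross ratios, which therefore lie in a group of bounded rank. They then apply [BS] to each cross ratio separately, at an exponential cost.

We use the same cancellation to choose coordinates freely at each place, and we treat all the cross ratios together. The local distance kernels are almost positive definite. The product formula then forces long products of cross ratios to have small height. This is incompatible with small rank, because at each place one of these products can be chosen to be large.

Combining positivity with the product formula is familiar from [HS] and [B]. Lemma 7 is the normalization used in the reduction theory of binary forms [SC]. The random grids in Lemma 8 are adapted from [NTV].

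## 2. Local preliminaries

In Sections 2 and 3, the field $F$ is either $\mathbb C$ or an algebraically closed field with a non-archimedean absolute value. Put $\chi=1$ in the first case and $\chi=0$ in the second. Give $F^2$ the Euclidean norm or the maximum norm, respectively. For distinct $x,y\in\mathbb P^1(F)$ put
$$\delta(x,y)=\frac{|x\wedge y|}{\|x\|\,\|y\|}\in(0,1],\qquad \lambda(x,y)=-\log\delta(x,y)\ge0 .$$

If $\chi=0$, then $\delta$ is an ultrametric, and $\lambda(x,y)>0$ exactly when $x,y$ lie in the same residue class.

If $\chi=1$, let $p_x$ be the stereographic image of $x$ on the unit sphere of $\mathbb R^3$. Then
$$\delta(x,y)=\tfrac12|p_x-p_y|,\qquad \langle p_x,p_y\rangle=1-2\delta(x,y)^2 .$$

Call a finite set $X\subset\mathbb P^1(F)$ *balanced* if $\sum_{x\in X}p_x=0$ when $\chi=1$, or if no residue class contains more than half of $X$ when $\chi=0$.

**Lemma 7.** *If $|X|\ge3$, then $\gamma X$ is balanced for some $\gamma\in \mathrm{SL}_2(F)$.*

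*Proof.* Let $\chi=0$. Every projective transformation is represented in $\mathrm{SL}_2(F)$, so we may assume $\infty\notin X$. Take a closed disc of least radius containing more than half of $X$. Its radius is a distance between two points of $X$, so an affine map takes it to the unit disc. By minimality, no residue class inside the disc contains more than half of $X$. The class of $\infty$ contains less than half.

Let $\chi=1$. Use unit representatives and put $f(\gamma)=\sum_{x\in X}\log\|\gamma x\|$. Suppose $\gamma$ has singular values $R\ge R^{-1}$, and let $e$ be a unit vector with $\|\gamma e\|=R^{-1}$. Then
$$\|\gamma x\|\ge\max(R\,|x\wedge e|,\ R^{-1}).$$
For all but at most one $x\in X$, the number $|x\wedge e|$ is at least half the minimal $\delta$-distance in $X$. So $f(\gamma)\ge(|X|-2)\log R-O_X(1)$, and $f$ attains its minimum at some $\gamma$.

Replace $X$ by $\gamma X$ and differentiate along $\exp(tG)$, with $G$ Hermitian of trace zero. This gives $\sum_x\langle Gx,x\rangle/\|x\|^2=0$. For the three Pauli matrices $G$, the summands are, up to sign, the coordinates of $p_x$. ∎

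The next lemma writes the archimedean kernel exactly as an average of ultrametric ones.

**Lemma 8.** *There is an absolute $C_0\ge0$ such that, for every finite $X\subset\mathbb P^1(F)$, there is a random symmetric real function $\mu$ on pairs of distinct points of $X$ with the following properties.*

*(i) For each $t\in\mathbb R$, the relation "$x=y$ or $\mu(x,y)>t$" is an equivalence relation. Write $\Pi_t$ for the resulting partition of $X$.*

*(ii) We have $\mathbb E\mu=\lambda$ and $\mu\le\lambda+C_0\chi$. Consequently $\mathbb E|\mu-\lambda|\le 2C_0\chi$.*

*(iii) If $\chi=1$ and $t\ge0$, then $\Pi_t$ has $\ll e^{3t}$ blocks, each of diameter $\ll e^{-t}$ on the sphere.*

*Proof.* If $\chi=0$, take $\mu=\lambda$.

Let $\chi=1$. Choose, independently and uniformly, $\theta\in[0,1)$, a rotation $R\in \mathrm{SO}(3)$, and $\xi_j\in\{0,1\}^3$ for $j\in\mathbb Z$. For $i\in\mathbb Z$, the $i$-th grid consists of the cubes
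$$2^\theta R\Big(2^i\big([0,1)^3+\nu\big)+\sum_{j<i}2^j\xi_j\Big),\qquad \nu\in\mathbb Z^3 .$$
These grids are nested. Given $\theta$ and $R$, each grid has a uniformly distributed offset and determines all finer grids. So the law of the system of cubes is invariant under translations. It is invariant under rotations by the choice of $R$. It is also invariant under dilations, since a dilation translates $\theta$ modulo 1 and shifts the indices.

For $p\ne q$, let $\ell(p,q)$ be the side length of the smallest cube containing both points. Then $\ell(p,q)\ge|p-q|/\sqrt3$. The grid with side in $(L/2,L]$ separates $p$ from $q$ with probability $\ll|p-q|/L$. Hence
$$\Pr\big(\ell(p,q)>L\big)\ll |p-q|/L.$$
So $\log(\ell(p,q)/|p-q|)$ is almost surely finite and has a finite mean $c_*$. By invariance, $c_*$ does not depend on $p,q$. Put
$$\mu(x,y)=c_*+\log2-\log\ell(p_x,p_y).$$
Then (ii) holds with $C_0=c_*+\log\sqrt3$. The partition $\Pi_t$ is cut out by the grid with side in $[e^{c_*-t},2e^{c_*-t})$. This gives (i) and (iii). ∎

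## 3. The local inequalities

Let $A,B\subset\mathbb P^1(F)$ be disjoint, with $|A|=|B|=N$, and put $X=A\cup B$. Define
$$m=\frac1{N^2}\sum_{a\in A,\,b\in B}\lambda(a,b),\qquad T=2\max_{\pi}\sum_{a\in A}\lambda(a,\pi a)+2C_0\chi N,$$
where $\pi$ runs over the bijections $A\to B$. Define also
$$D=\max_{c,c'}\Big|\sum_{a,b}c_ac'_b\,\lambda(a,b)\Big|,$$
where $c\in[-1,1]^A$ and $c'\in[-1,1]^B$ each have sum zero.

For $A'\subset A$ and $B'\subset B$ with $|A'|=|B'|$, put $z=1_{A'}-1_{B'}$ and
$$Q(A',B')=\sum_{x\ne y}z_xz_y\,\lambda(x,y).$$
The sum is over ordered pairs in $X$.

**Proposition 9.** *(a) We always have $Q(A',B')\ge -T$.*

*(b) There is an absolute $N_0$ such that, if $X$ is balanced and $N\ge N_0$, then*
$$N^2(m+\chi)\ll D+Q(A,B)+T .$$

*Proof of (a).* Take $\mu$ from Lemma 8, and write $z(U)=\sum_{x\in U}z_x$. We have
$$\mu(x,y)=\int_{\mathbb R}\big(1_{\mu(x,y)>t}-1_{t<0}\big)\,dt.$$
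Since $\sum z_x=0$, it follows that
$$\sum_{x\ne y}z_xz_y\,\mu(x,y)=\int_{-\infty}^0\sum_{U\in\Pi_t}z(U)^2\,dt+\int_0^\infty\sum_{U\in\Pi_t}\Big(z(U)^2-|A'\cap U|-|B'\cap U|\Big)dt.\tag{2}$$
The first integral is nonnegative. In the second we use
$$|A'\cap U|+|B'\cap U|\le|z(U)|+2\min(|A\cap U|,|B\cap U|).$$

There is a bijection $\pi:A\to B$ such that every block $U$ of every $\Pi_t$ contains exactly $\min(|A\cap U|,|B\cap U|)$ pairs $\{a,\pi a\}$. To construct it, go through the finitely many distinct partitions from finest to coarsest. In each block, match as many of the still unmatched points of $A$ and $B$ as possible. For this $\pi$, Lemma 8(ii) gives
$$\int_0^\infty\sum_{U\in\Pi_t}\min(|A\cap U|,|B\cap U|)\,dt=\sum_a\max(\mu(a,\pi a),0)\le T/2 .$$
Taking expectations in (2), we obtain
$$Q(A',B')+T\ge\mathbb E I,\qquad I:=\int_0^\infty\sum_{U\in\Pi_t}\big(z(U)^2-|z(U)|\big)\,dt.\tag{3}$$
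Every term in $I$ is nonnegative, because $z(U)$ is an integer. This proves (a).

*Proof of (b).* Take $z=1_A-1_B$, and put $J=(Q(A,B)+T)/N^2\ge0$. By (3), Lemma 8(ii) and Markov's inequality, we can fix one $\mu$ such that
$$I\le3N^2J,\qquad \sum_{a,b}|\mu(a,b)-\lambda(a,b)|\le6C_0\chi N^2.\tag{4}$$

**Step 1.** We first show that
$$m\ll D/N^2+J+\chi.\tag{5}$$

Put $t_0=\chi(C_0+\log4)$. For $t\ge t_0$, every block $U\in\Pi_t$ satisfies $|U|\le16N/15$. Indeed, if $\chi=0$, then $U$ lies in one residue class, so $|U|\le N$. If $\chi=1$, distinct points $x,y\in U$ have $\delta(x,y)<1/4$, so $\langle p_x,p_y\rangle\ge7/8$. For any $x\in U$, balance then gives
$$0=\sum_{y\in X}\langle p_x,p_y\rangle\ge\tfrac78|U|-(2N-|U|),$$
which is the claimed bound.

Call a block *heavy* if it contains more than $3N/4$ points of $A$, or more than $3N/4$ points of $B$. For $t\ge t_0$, a heavy block satisfies
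$$|z(U)|\ge 3N/2-16N/15>2N/5 .$$
Let $t_1$ be the least $t\ge t_0$ for which $\Pi_t$ has no heavy block. It exists because $\Pi_t$ is a right-continuous step function of $t$ and eventually consists of singletons. For large $N_0$ we have $I\gg N^2(t_1-t_0)$. So (4) gives $t_1\ll J+\chi$.

Put $\mu'=\max(\mu-t_1,0)$. Since $\lambda\ge0$, we have $|\mu'-\lambda|\le|\mu-\lambda|+t_1$. Hence
$$W:=\sum_{a,b}|\mu'(a,b)-\lambda(a,b)|\ll N^2(J+\chi).$$

For $U\in\Pi_{t_1}$, put $\alpha_U=|A\cap U|/N$ and $\beta_U=|B\cap U|/N$. Both are at most $3/4$. Choose independent uniform signs $e_U$, write $U(x)$ for the block of $x$, and set
$$c_a=e_{U(a)}-\sum_U\alpha_Ue_U,\qquad c'_b=e_{U(b)}-\sum_U\beta_Ue_U .$$
Both vectors have sum zero and entries in $[-2,2]$. If $a,b$ lie in the same block $U$, then
$$\mathbb E\,c_ac'_b=(1-\alpha_U)(1-\beta_U)+\sum_{U'\ne U}\alpha_{U'}\beta_{U'}\ge\frac1{16}.$$
If they lie in different blocks, then $\mu'(a,b)=0$. Therefore
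$$\frac{N^2m-W}{16}\le\frac1{16}\sum_{a,b}\mu'(a,b)\le\mathbb E\sum_{a,b}c_ac'_b\,\mu'(a,b)\le4D+4W .$$
This proves (5), and hence (b) when $\chi=0$.

**Step 2.** Let $\chi=1$, and put $\eta=J+1/N$. Let $\eta_0\in(0,1)$ be a small absolute constant, fixed below, and take $N_0\ge2/\eta_0$. If $\eta\ge\eta_0$, then $J\ge\eta_0/2$, and (b) follows from (5). So assume $\eta<\eta_0$, and put $\zeta=\eta^{1/5}=e^{-L}$.

By (4), some $t\in[L,L+1]$ satisfies
$$\sum_{U\in\Pi_t}z(U)^2\le3N^2J+2N\le3N^2\eta .$$
By Lemma 8(iii) and the Cauchy–Schwarz inequality,
$$\sum_{U\in\Pi_t}|z(U)|\ll N\zeta^{-3/2}\eta^{1/2}=N\zeta .$$
The blocks have diameter $\ll\zeta$. Let $f$ be a coordinate function on $\mathbb R^3$, or a product of two such functions. Replacing $f$ by one of its values on each block gives
$$\frac1N\sum_af(p_a)-\frac1N\sum_bf(p_b)=O(\zeta).\tag{6}$$

Let $P$ be the mean of the $p_a$. By balance, the mean of the $p_b$ is $-P$, so $|P|\ll\zeta$ by (6). Let $G_A$ and $G_B$ be the means of the matrices $p_ap_a^{\mathsf T}$ and $p_bp_b^{\mathsf T}$. By (6), $G_B=G_A+O(\zeta)$. Also $\operatorname{tr}G_A^2\ge1/3$, since $G_A$ is a symmetric $3\times3$ matrix of trace 1. Write $u_{ab}=\langle p_a,p_b\rangle$. For small $\eta_0$ we get
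$$\frac1{N^2}\sum_{a,b}(u_{ab}+u_{ab}^2)=-|P|^2+\operatorname{tr}(G_AG_B)\ge\frac14.\tag{7}$$

For each pair, $\lambda=\frac12\log\frac2{1-u}$ with $-1\le u<1$. We need two elementary inequalities:
$$u\lambda\ge\frac{\log2}{2}(u+u^2),\qquad u\lambda\ge\lambda-\frac1e.\tag{8}$$
The first says that $u\,(-\log(1-u)-u\log2)\ge0$. This holds because the second factor is convex and vanishes at $u=-1$ and $u=0$. The second inequality holds because $(1-u)\lambda=-\delta^2\log\delta^2$.

Put $Y=N^{-2}\sum_{a,b}u_{ab}\lambda(a,b)$. By (7) and (8), we have $Y\ge(\log 2)/8>1/12$ and $Y\ge m-1$. Hence
$$m+1\le Y+2\le25Y.$$

Each coordinate of $(p_a-P)/2$ is an admissible $c$ in the definition of $D$. Each coordinate of $(p_b+P)/2$ is an admissible $c'$. So
$$\sum_{a,b}\langle p_a-P,\ p_b+P\rangle\,\lambda(a,b)\le12D .$$
The inner product equals $u_{ab}+O(\zeta)$, and $\lambda\ge0$. Therefore
$$\frac{m+1}{25}\le Y\le\frac{12D}{N^2}+O(\zeta m).$$
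For small $\eta_0$ this gives $m+1\ll D/N^2$, which completes the proof. ∎

## 4. Proof of Theorem 1

### Reductions

Passing to subsets does not increase the rank. So we may assume $|A|=|B|=N$, with $N$ even and $N\ge N_0$.

Fix representative vectors for the points of $X=A\cup B$. Consider the $\mathbb Q$-algebra generated by their coordinates and by all $(x\wedge y)^{-1}$ with $x\ne y$. Its quotient by a maximal ideal is a number field $K$. The images of the points are distinct, and $\Gamma(A,B)$ maps onto the corresponding group of the images. So we may assume $k=K$, and that $\Gamma=\Gamma(A,B)$ has rank at most $r$.

For each place $v$ of $K$, let $|\cdot|_v$ extend the standard absolute value of $\mathbb Q$. Put $w_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Let $\chi_v=1$ for archimedean $v$, and $\chi_v=0$ otherwise. Then
$$\sum_vw_v\log|\xi|_v=0\quad(\xi\in K^*),\qquad\sum_vw_v\chi_v=1 .$$

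By Lemma 7, choose $\gamma_v\in \mathrm{SL}_2(\overline{K_v})$ such that $\gamma_vX$ is balanced. For all but finitely many $v$, all the $\|x\|_v$ and all the $|x\wedge y|_v$ with $x\neq y$ equal 1. At these places take $\gamma_v=1$. Put
$$\lambda_v(x,y)=\lambda(\gamma_vx,\gamma_vy)=-\log|x\wedge y|_v+\log\|\gamma_vx\|_v+\log\|\gamma_vy\|_v.\tag{9}$$
Let $m_v,T_v,D_v,Q_v$ be the quantities of Section 3 for $\gamma_vA$ and $\gamma_vB$. They vanish for almost all $v$.

Put $h(x)=\sum_vw_v\log\|\gamma_vx\|_v$. The product formula gives
$$\sum_vw_v\lambda_v(x,y)=h(x)+h(y)\ge0\qquad(x\ne y).\tag{10}$$
In particular,
$$H:=\sum_vw_vm_v=\frac1N\sum_{x\in X}h(x)\ge0 .$$

### The rank hypothesis

For a finitely supported real function $f$ on the places, put $\|f\|_1=\sum_vw_v|f(v)|$. Let $V$ be the real span of the functions $v\mapsto\log|\xi|_v$ with $\xi\in\Gamma$. Then $\dim V\le r$.

If $c\in\mathbb R^A$ and $c'\in\mathbb R^B$ have sum zero, then
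$$\Big(v\mapsto\sum_{a,b}c_ac'_b\,\lambda_v(a,b)\Big)\in V.\tag{11}$$
By bilinearity it suffices to check this for $c=1_a-1_{a'}$ and $c'=1_b-1_{b'}$. In that case the one-point terms of (9) cancel. What remains is $-\log|\cdot|_v$ of a generator of $\Gamma$.

By Auerbach's lemma, $V$ has a basis $(f_i)$ with $\|f_i\|_1=1$ such that the coordinates of every $f\in V$ are at most $\|f\|_1$ in absolute value. Put $\Phi=\sum_i|f_i|$. Then
$$|f(v)|\le\Phi(v)\,\|f\|_1\quad(f\in V),\qquad\sum_vw_v\Phi(v)\le r.\tag{12}$$

### Bounding $T_v$

For $a\in A$ and $b\in B$, put
$$g_{ab}(v)=\frac1{N^2}\sum_{a'\in A,\,b'\in B}\big(\lambda_v(a,b)-\lambda_v(a,b')-\lambda_v(a',b)+\lambda_v(a',b')\big).$$
By (11), $g_{ab}\in V$. Since $\lambda_v\ge0$, (10) gives
$$\|g_{ab}\|_1\le2\big(h(a)+h(b)+H\big).$$
For any bijection $\pi:A\to B$, it follows from (12) that
$$\sum_a\lambda_v(a,\pi a)=Nm_v+\sum_ag_{a,\pi a}(v)\le Nm_v+4NH\,\Phi(v).$$
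The right side does not depend on $\pi$. Hence
$$\mathcal T:=\sum_vw_vT_v\le(8r+2)NH+2C_0N\ll(r+1)N(H+1).\tag{13}$$

### Bounding $Q_v$

Let $A'\subset A$ and $B'\subset B$ have equal size, and put $z=1_{A'}-1_{B'}$. Since $\sum_{y\ne x}z_y=-z_x$, (10) gives
$$\sum_vw_vQ_v(A',B')=-2\sum_{x\in A'\cup B'}h(x)\le0 .$$
For the last inequality, pair the points of $A'$ with those of $B'$ and use (10) again. By Proposition 9(a), $|Q_v|\le Q_v+2T_v$. Therefore
$$\sum_vw_v|Q_v(A',B')|\le2\mathcal T.\tag{14}$$

### Bounding $D_v$

Let $A=A_1\sqcup A_2$ and $B=B_1\sqcup B_2$ be partitions into halves. Put $c=1_{A_1}-1_{A_2}$ and $c'=1_{B_1}-1_{B_2}$. Then
$$2\sum_{a,b}c_ac'_b\,\lambda_v(a,b)=Q_v(A_1,B_2)+Q_v(A_2,B_1)-Q_v(A_1,B_1)-Q_v(A_2,B_2).$$
By (14), the function in (11) has norm at most $4\mathcal T$ for these $c,c'$. By (12), its value at any place $v$ is at most $4\mathcal T\Phi(v)$ in absolute value.

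The maximum defining $D_v$ is attained at extreme points $c,c'$ of the two polytopes. An extreme point has at most one coordinate different from $\pm1$. As $N$ is even and the sum is zero, that coordinate is an odd integer, so it is $\pm1$ as well. Thus the extreme points are exactly the vectors just considered. Hence $D_v\le4\mathcal T\Phi(v)$ for every $v$, and
$$\sum_vw_vD_v\le4r\mathcal T.\tag{15}$$

### Conclusion

Multiply Proposition 9(b) by $w_v$ and sum over $v$. By (13), (14) and (15),
$$N^2(H+1)\ll\sum_vw_v\big(D_v+Q_v(A,B)+T_v\big)\le(4r+3)\mathcal T\ll(r+1)^2N(H+1).$$
Dividing by $N(H+1)$ gives $N\ll(r+1)^2$. All the constants are effectively computable. ∎

## 5. Proofs of the corollaries

**Corollary 2.** Suppose the set has $M$ elements. Choose disjoint subsets $A,B$ of size $\lfloor M/2\rfloor$. Then $\Gamma(A,B)$ lies in the group of $S$-units, which has rank $s-1$. So $\lfloor M/2\rfloor\le Cs^2$. For $M(K)$, take $S$ to be the set of archimedean places, so that $s\le n$. ∎

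**Corollary 3.** We use two published facts:

- $\sigma_n\sim (n/e)\,2^{-n/2}$, from [R];
- unconditionally, $|\Delta_K|^{1/n}\ge4\pi e^{\gamma}-o(1)$ as $n\to\infty$, where $\gamma$ is Euler's constant [O, (2.5)].

By Stirling's formula, both coefficients of $|\Delta_K|^{1/2}$ in (1) are at least $(\pi e+o(1))^{-n/2}$. By Corollary 2, $M(K)^{1/n}\to1$. So (1) forces $|\Delta_K|^{1/n}\le\pi e+o(1)$. Since $\pi e<9$ and $4\pi e^\gamma>22$, the degree $n$ is bounded. Then (1) bounds $|\Delta_K|$, and Hermite's theorem leaves finitely many fields. ∎

**Corollary 4.** (a) Choose $A'\subset A$ and $B'\subset B$ of size $\lfloor N/2\rfloor$ with $A'\cap(-B')=\emptyset$. The group $\Gamma(A',-B')$ lies in the group generated by the nonzero elements of $A+B$. By Theorem 1, the latter group has rank $\rho\ge cN^{1/2}-1$. Its generating set contains $\rho$ independent elements, and these have $\binom{\rho+j-1}{j}$ distinct $j$-fold products.

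(b) Positive integers composed of $w$ given primes generate a group of rank at most $w$. For $a+b$, apply (a). For $ab+1$, apply Theorem 1 to the points $(a,1)$ and $(-1,b)$, whose determinant is $ab+1$. In both cases $w\ge1$, so $N\ll w^2$. ∎

**Corollary 5.** Write $\mathcal A(x)$ for the counting function of $\mathcal A$. We use [EH, Theorem 2.1] with $f(m)=m^\varepsilon$. It provides an absolute $\kappa>0$ with the following property. If $0<\varepsilon\le\kappa$, $|\mathcal A|,|\mathcal B|\ge2$, and $\mathcal A+\mathcal B$ agrees with $\mathcal S_\varepsilon$ up to finitely many elements, then
$$\max(\mathcal A(x),\mathcal B(x))\ll x^{1/2}\log^4x .$$
In this proof, implied constants may depend on $\varepsilon$, $\mathcal A$ and $\mathcal B$.

Put $\varepsilon_0=\min(\kappa,1/5)$, and suppose that such a decomposition exists with $\varepsilon\le\varepsilon_0$. By Dickman's theorem, $\mathcal S_\varepsilon$ has positive density. So $\mathcal A(x)\mathcal B(x)\gg x$ for large $x$, and therefore
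$$\min(\mathcal A(x),\mathcal B(x))\gg x^{1/2}/\log^4x .$$
For large $x$, every sum $a+b$ with $a\in\mathcal A$, $b\in\mathcal B$ and $a,b\le x$ has all its prime factors at most $(2x)^\varepsilon$. Corollary 4(b) then gives
$$\min(\mathcal A(x),\mathcal B(x))\ll x^{2\varepsilon}\le x^{2/5},$$
a contradiction. ∎

**Corollary 6.** Let $x_i=\varphi^i(x_0)$, for $i\in\mathbb Z/q\mathbb Z$, be a cycle of exact length $q\ge2$. For $v\notin S$, let $\delta_v$ be the metric $\delta$ at $v$ in the given coordinates.

A map with good reduction does not increase $\delta_v$ [Si, Theorem 2.17]. Going once around the cycle shows that $\delta_v(x_i,x_j)=\delta_v(x_0,x_{j-i})$. By the ultrametric inequality, each set $\{j:\delta_v(x_0,x_j)\le t\}$ with $t\ge0$ is a subgroup of $\mathbb Z/q\mathbb Z$. So, as is well known, $\delta_v(x_i,x_j)$ depends only on $v$ and $\gcd(i-j,q)$.

Let $\xi$ be a cross ratio of points of the cycle. Then $(\log|\xi|_v)_{v\notin S}$ is an integer combination of the vectors $(\log\delta_v(x_0,x_d))_{v\notin S}$, where $d$ runs over the proper divisors of $q$. The map $\xi\mapsto(\log|\xi|_v)_{v\notin S}$ has the $S$-units as its kernel. Hence the cross ratios generate a group of rank at most $s-1+\tau(q)$, where $\tau$ is the divisor function.

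Apply Theorem 1 to two disjoint subsets of the cycle of size $\lfloor q/2\rfloor$. This gives $\lfloor q/2\rfloor\le C(s+\tau(q))^2$. Since $\tau(q)\ll q^{1/3}$, we conclude that $q\ll s^2$. ∎
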